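\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The sharp uniqueness class and measure data\\ for the transport-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonnegative weak solutions of the transport-Stokes system in $\R^3$. For data in $L^1\cap L^p$ with $p\geq3$, Mecherbet and Sueur proved global existence and uniqueness in $C_t(L^1\cap L^p)$. First we determine how far this uniqueness class can be enlarged. For every such datum, and more generally for every nonzero datum in $L^1\cap L^{3,\infty}$, the solution is unique in $L^\infty_t(L^1\cap L^{5/4})$, whereas there are infinitely many solutions in $C_t(L^1\cap L^q)$ for each $q<5/4$, even if the datum is smooth. Secondly, we prove that every finite nonnegative measure, for instance a Dirac mass, is the datum of global weak solutions. Both constructions rest on a hierarchy of pairs of Hadamard-Rybczy\'nski droplets, each pair being built and dismantled by smaller and faster ones.
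\end{abstract}

\tableofcontents

\section{Introduction and earlier results}

This paper deals with the Cauchy problem
\begin{equation}\label{TS}
\left\{
\begin{array}{rcll}
\partial_t\rho+\div(\rho u)&=&0&\text{in }\R^+\times\R^3,\\
-\Delta u+\nabla P&=&-\rho e_3&\text{in }\R^+\times\R^3,\\
\div u&=&0&\text{in }\R^+\times\R^3,\\
\rho(0,\cdot)&=&\rho_0&\text{in }\R^3,
\end{array}
\right.
\end{equation}
where $\rho\geq0$ and $u$ vanishes at infinity, so that
\begin{equation}\label{kernel}
u=K*\rho,\qquad K(x)=-\frac1{8\pi}\Big(\frac{e_3}{|x|}+\frac{x_3\,x}{|x|^3}\Big).
\end{equation}
It describes a dilute suspension settling without inertia in a viscous fluid, see \cite{Hofer,Mecherbet}.

Global well-posedness was obtained for regular data in \cite{Hofer} and for bounded data in \cite{HS,Mecherbet2}. The main theorem of Mecherbet and Sueur \cite[Theorem 2.1]{MS} states that a probability density $\rho_0\in L^p$, $p\geq3$, generates a unique solution in $C([0,\infty);L^1\cap L^p)$. These authors asked about lower regularity, and named measures as a natural goal. Inversi \cite{Inversi} constructed Lagrangian solutions for data in $L^1$, which are distributional solutions if the datum is also in $L^{6/5}$. He proved uniqueness for data in a Yudovich-type refinement of $L^3$, and showed that distributional solutions in $L^\infty_t(L^1\cap L^{3/2})$ are Lagrangian. A fractional version of \eqref{TS} is studied in \cite{Cobb}, and densities carried by a surface in \cite{Sheets}. We know of no existence result for general measures.

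The exponent $3/2$ comes from the theory of DiPerna and Lions \cite{DL}, which has since been improved. On the three-dimensional torus, for a given field $u\in L^1_tW^{1,r}$, Bru\`e, Colombo and De Lellis \cite{BCD} proved uniqueness of nonnegative solutions of the continuity equation in $L^\infty_tL^q$ when $\frac1r+\frac2{3q}<1$. Signed solutions and the case of equality were treated very recently by Colombo and Sorella \cite{CS} and by Huysmans \cite{Huysmans}. In \eqref{TS} one has $\frac1r=\frac1q-\frac13$, and equality corresponds to $q=5/4$.

Bru\`e, Colombo and Kumar \cite{BCK1} showed that this range is sharp for the linear equation, where the velocity can be designed freely. This leaves the question open for an equation in which the velocity is determined by the density. For the two-dimensional Euler equations, the sharp exponent for renormalization is asked for in \cite{BCK2}, where non-renormalized solutions are built with vorticity in $L^p$ for $p$ slightly larger than $1$. We solve the corresponding problem for \eqref{TS}, and the same construction yields solutions for all measure data.

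\section{Statement of the main results}

\subsection{The sharp uniqueness class}

\begin{defi}
Let $\rho_0$ be a finite nonnegative measure on $\R^3$. A weak solution of \eqref{TS} is a nonnegative function $\rho\in L^\infty(0,\infty;L^1(\R^3))$ such that, with $u=K*\rho$, one has $\rho u\in L^1((0,T)\times\R^3)$ for all $T>0$ and
\[
\int_0^\infty\!\!\int\rho\,(\partial_t\varphi+u\cdot\nabla\varphi)\,dx\,dt+\int\varphi(0,\cdot)\,d\rho_0=0
\qquad\text{for all }\varphi\in C_c^\infty([0,\infty)\times\R^3).
\]
\end{defi}

Weak solutions conserve mass, since the flux is integrable.

\begin{thm}\label{thm1}
Let $\rho_0\in L^1\cap L^{3,\infty}(\R^3)$ be nonnegative and not identically zero.
\begin{itemize}
\item[(i)] There is exactly one weak solution in $L^\infty_{\loc}([0,\infty);L^{5/4})$. Its velocity is bounded and log-Lipschitz, and $\rho(t)$ is the image of $\rho_0$ by the flow.
\item[(ii)] For every $q\in[1,5/4)$ there are infinitely many weak solutions which are bounded and continuous from $[0,\infty)$ to $L^1\cap L^q$.
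\end{itemize}
Part (ii) holds for every nonzero nonnegative $\rho_0\in L^1\cap L^p$ with $p>3/2$.
\end{thm}

\begin{rem}
The main novelty is (ii). Part (i) combines a renormalization property in $L^{5/4}$ with the stability argument of \cite{MS}, which turns out to need only the weak $L^3$ norm. On the torus, this renormalization property is a consequence of the linear result of \cite{Huysmans}. We give a short direct proof in $\R^3$, which uses the sign of $\rho$ and the formula \eqref{kernel}.
\end{rem}

\subsection{Global existence for measure data}

\begin{thm}\label{thm2}
Let $\rho_0$ be any nonzero finite nonnegative Borel measure on $\R^3$, let $q\in[1,5/4)$ and $T>0$. There are infinitely many weak solutions with datum $\rho_0$ such that
\[
\rho\in C((0,\infty);L^1\cap L^q)\cap L^\infty((T,\infty)\times\R^3).
\]
\end{thm}

No moment or energy assumption is made, and the product $\rho u$ is an ordinary integrable function up to $t=0$.

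\begin{rem}
The exponent is again sharp. By Lemma \ref{renorm} below, a weak solution in $L^\infty_{\loc}((0,\infty);L^{5/4})$ has a constant $L^{5/4}$ norm, which forces $\rho_0\in L^{5/4}$.
\end{rem}

\subsection{Transfers of mass}

Theorems \ref{thm1}(ii) and \ref{thm2} follow from a statement which says that the system can, with no external force, move a prescribed part of the density to a prescribed place further down.

Let $\cE$ be the set of nonnegative functions in $L^1\cap L^\infty(\R^3)$. By \cite[Theorem 2.1]{MS} and scaling, each datum in $\cE$ generates a global solution, transported by its bounded Lipschitz velocity. We call it \emph{regular}. A \emph{broken solution} on $[0,\tau]$ is a right-continuous map $\rho:[0,\tau]\to\cE$ of constant mass which is a regular solution between finitely many jump times in $(0,\tau]$. We measure the jumps by
\[
\cJ(\rho)=\sum_t\|\rho(t)-\rho(t^-)\|_*,\qquad
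\|f\|_*=\sup\Big\{\int\varphi f:\ \varphi\text{ bounded and $1$-Lipschitz}\Big\}.
\]
The velocity $K*\rho$ of a broken solution has a measure-preserving flow $X_t$. We write
\[
f^t=f\circ X_t^{-1},\qquad \cI(f)=\sup_x\int\frac{|f(y)|}{|x-y|}\,dy .
\]
We say that $\rho$ is \emph{$\eps$-Lagrangian} on an interval if, for some $b\in\cE$, one has $\rho(t)\geq b^t$ and $\int(\rho(t)-b^t)\leq\eps$ in its interior.

Fix $q\in(6/5,5/4)$ and set
\begin{equation}\label{exponents}
\theta=\frac3q-2,\qquad\delta=5\theta-2\in\Big(0,\frac12\Big),\qquad\kappa=\frac\delta{12}.
\end{equation}
For a large integer $s$ we set
\[
S=2^s,\qquad N=2^{s^2},\qquad c_*=\frac N{S^3},\qquad |x|_N=\max\Big(|(x_1,x_2)|,\frac{|x_3|}N\Big).
\]
Thus $|x|_N\leq|x|\leq2N|x|_N$. Let $Q(x,c)$ be the closed ball for $|\cdot|_N$, which is a tall cylinder. The \emph{drift} of a time-dependent density $\psi$ on a time interval is
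\[
\sup\Big|\int_{t_1}^{t_2}(K*\psi(t))(X_t(x))\,dt\Big|_N ,
\]
the supremum being over $x\in\R^3$ and $t_1<t_2$ in that interval.

\begin{prop}\label{transfer}
There are $s$ and $A$, depending only on $q$, with the following property. Let $n\geq0$ be an integer, and let $U,r,c>0$ and $x_0,x_1\in\R^3$ satisfy
\[
c\geq S^3Nr,\qquad|x_1-x_0+sNc\,e_3|_N\leq3c .
\]
Let $a,g,h\in\cE$ satisfy
\[
m:=\int g=\int h\leq2Ur,\qquad\supp g\subset Q(x_0,c/S),\qquad\supp h\subset Q(x_1,c/S).
\]
Then there is a broken solution on some interval $[0,\tau]$, with $0\leq\tau\leq s^4Nc/U$ and $\rho(0)=a+g$, of the form
\[
\rho(t)=a^t+\phi(t)+\psi(t),\qquad0\leq\phi(t)\leq(g+h)^t,\qquad\psi(t)\geq0,
\]
such that:
\begin{itemize}
\item[(a)] $\|\psi(t)\|_{L^q}\leq AUr^\theta$ and $\supp\psi(t)\subset B(x_0,2sNc)$;
\item[(b)] the drift of $\psi$ is at most $\sigma:=c_*r\,(c/(Nr))^\kappa$;
\item[(c)] $\cJ(\rho)\leq2^{1-n}sNcm$;
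\item[(d)] either $\rho(\tau)=(a+h)^\tau$, or $\cI((a+g+h)^\tau)\geq U/N^2$;
\item[(e)] if $\eps>2^{-n}m$, then $[0,\tau]$ is a union of intervals on which $\rho$ is $\eps$-Lagrangian, whose number is bounded in terms of $q$ and of upper bounds for $U,c,m,1/\eps$ only.
\end{itemize}
\end{prop}

We call such a solution a \emph{transfer of depth $n$}, and we call it \emph{complete} in the first case of (d).

Here is the heuristic reason for the exponent. A droplet of radius $r$ and speed $U$ has mass of order $Ur$ and $L^q$ norm of order $Ur^\theta$. To form it from a cloud of size $d$, cut the cloud into $\nu^3$ pieces and move them one at a time, as droplets of speed $\nu^{2+\delta}U$. This takes a time $\nu^{1-\delta}d/U$. Each piece travels $\nu$ times the size of its cell. If the large droplet does the same, its trip lasts $\nu d/U$, so the preparation is affordable when $\delta>0$. The ratio of the $L^q$ norms of the small and the large droplets is $\nu^{2+\delta-(5+\delta)\theta}$. It can be made small with $\delta>0$ exactly when $q<5/4$.

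This count is the one behind the threshold $1-1/d$ of branched transport in dimension $d$, see \cite{Xia}. The idea of a self-similar scheme in which one small region is active at a time is taken from \cite{BCK1}, and exact travelling waves serve as building blocks in \cite{BCK2}. Two difficulties are specific to \eqref{TS}. A spherical droplet only falls vertically, so we use pairs of droplets, which fall obliquely. Moreover, the $L^q$ bound leaves no time to assemble a droplet before it moves, so it has to be fed and then eroded during its fall.

\subsection{Some open questions}
\begin{itemize}
\item Our solutions depend on $q$. We do not know whether uniqueness holds in $L^\infty_tL^{5/4,\infty}$.
\item Theorem \ref{thm2} is an existence result only. It does not say which solutions, if any, arise in the mean field limit when $\rho_0$ is singular.
\end{itemize}

Section \ref{prelim} collects some tools. Theorem \ref{thm1}(i) is proved in Section \ref{sec-uniq}, Proposition \ref{transfer} in Section \ref{sec-transfer}, and the two constructions are completed in Sections \ref{sec-nonuniq} and \ref{sec-measure}.

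\section{Some preliminary facts}\label{prelim}

\subsection{The kernel}
The kernel $K$ is even and satisfies
\begin{equation}\label{Kbounds}
|K(x)|\leq\frac1{4\pi|x|},\qquad|K(x)|\leq-2K_3(x),\qquad|K(x)-K(y)|\leq C\frac{|x-y|}{|x||y|}.
\end{equation}
By H\"older's inequality,
\begin{equation}\label{Ibound}
\|K*f\|_{L^\infty}\leq\cI(f)\leq C_p\|f\|_{L^1\cap L^p}\qquad\text{for }p>3/2 .
\end{equation}
In particular $t\mapsto\cI(f^t)$ is continuous for $f\in\cE$. If $f\in\cE$ is supported in a ball of radius $2$, and $X,Y$ are measure-preserving homeomorphisms, then
\begin{equation}\label{stab}
\|K*(f\circ X^{-1}-f\circ Y^{-1})\|_{L^\infty}+|\cI(f\circ X^{-1})-\cI(f\circ Y^{-1})|\leq C\|f\|_{L^\infty}\sup_{\supp f}|X-Y| .
\end{equation}
Indeed the last bound in \eqref{Kbounds} also holds for the kernel $1/|x|$, and $\int_F|z|^{-2}dz\leq C|F|^{1/3}$ for every set $F$.

\subsection{Spherical droplets}
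We use the classical formula of Hadamard and Rybczy\'nski \cite{Hadamard,Ryb}, see also \cite{Mecherbet2}:
\[
(K*\mathbf 1_{B(0,1)})(x)=-\frac13e_3+\frac1{15}\big(2|x|^2e_3-x_3x\big)\qquad\text{for }|x|\leq1 .
\]
By scaling, if $b$ is the uniform density of mass $\mu$ on a ball of radius $R$, then
\begin{equation}\label{HR}
K*b+\frac\mu{5\pi R}\,e_3\quad\text{is tangent to the boundary of the ball.}
\end{equation}

\subsection{Compactness}

\begin{lem}\label{compact}
Let $6/5<q<3/2$. Let $\rho_n$ be broken solutions on $[0,T]$, bounded in $L^\infty_t(L^1\cap L^q)$, with $\cJ(\rho_n)\to0$. Then a subsequence converges weakly in $L^q$, for every $t$, to a weakly continuous weak solution $\rho$ on $[0,T]$ with datum $\rho(0)$.

Assume also that for each $\eps>0$ and all large $n$, $[0,T]$ is a union of intervals on which $\rho_n$ is $\eps$-Lagrangian, their number being bounded independently of $n$. Then $\rho\in C([0,T];L^p)$ for $1\leq p<q$.
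\end{lem}

\begin{proof}
The velocities $u_n$ are bounded in $L^\infty_tL^{q'}$ by the Hardy-Littlewood-Sobolev inequality. Hence $\|\rho_n(t)-\rho_n(t')\|_*\leq C|t-t'|+\cJ(\rho_n)$, and the Ascoli argument gives the convergence. For each $t$, $u_n(t)$ is bounded in $W^{2,q}_{\loc}$, which embeds compactly in $L^{q'}_{\loc}$ because $q>6/5$. So $\rho_nu_n$ converges to $\rho u$ in distributions for each $t$, and dominated convergence gives the equation.

For the second part, fix $\eps$ and extract so that the endpoints of the intervals converge. Consider a nondegenerate limit interval $I$ and the corresponding functions $b_n^t\leq\rho_n(t)$. Replacing $b_n$ by $\min(b_n,H)$ removes a mass at most $CH^{1-q}$, which is less than $\eps$ for large $H$. A weak limit of these truncations is a bounded solution $b$ of $\partial_tb+\div(bu)=0$ on $I$, with $0\leq b\leq\rho$ and $\int(\rho-b)\leq2\eps$. By \cite{DL} it is renormalized, so $\int b$ and $\int b^2$ are constant and $b\in C(\bar I;L^1)$. By weak continuity, $\|\rho(t)-b(t)\|_{L^1}\leq2\eps$ on all of $\bar I$. Since $\eps$ is arbitrary, $\rho\in C([0,T];L^1)$, and we conclude by interpolation.
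\end{proof}

\section{Proof of Theorem \ref{thm1}(i)}\label{sec-uniq}

\subsection{Renormalization}

\begin{lem}\label{renorm}
Let $\rho\in L^\infty(0,T;L^{5/4})$ be a weak solution. Let $\beta\in C^1([0,\infty))$ satisfy $\beta(0)=0$ and $\beta'=0$ on some half-line $[\lambda,\infty)$. Then $\partial_t\beta(\rho)+\div(\beta(\rho)u)=0$, with datum $\beta(\rho_0)$. In particular $\rho(t)$ and $\rho_0$ have the same distribution function for almost every $t$.
\end{lem}

\begin{proof}
Let $\chi(z)=\pi^{-2}(1+|z|^2)^{-2}$, $\chi_\eps=\eps^{-3}\chi(\cdot/\eps)$ and $\rho_\eps=\rho*\chi_\eps$. Note that $|z||\nabla\chi_\eps(z)|\leq4\chi_\eps(z)$. We have $\partial_t\rho_\eps+u\cdot\nabla\rho_\eps=r_\eps[\rho]$, where
\[
r_\eps[f](x)=\int f(y)\,(u(x)-u(y))\cdot\nabla\chi_\eps(x-y)\,dy .
\]
It is enough to show that, at each fixed time, $\int_{\{\rho_\eps\leq\lambda\}}|r_\eps[\rho]|$ tends to $0$ and is bounded in terms of $\lambda$ and $\|\rho\|_{L^1\cap L^{5/4}}$.

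The function $G=|\cdot|^{-2}*\rho$ belongs to $L^{15/7}$, and so does $\nabla u$. Write $\rho=\min(\rho,H)+\rho^H$. The commutator lemma of \cite{DL}, whose proof only needs $|z||\nabla\chi|\in L^1$, gives $\|r_\eps[f]\|_{L^1}\leq C\|f\|_{L^{15/8}}\|\nabla u\|_{L^{15/7}}$ and $r_\eps[f]\to0$ in $L^1$ for $f=\min(\rho,H)$.

To treat $\rho^H$, we split the integral defining $u$ according to whether $|z-y|\geq|x-y|$ or not. By \eqref{Kbounds},
\begin{equation}\label{asym}
|u(x)-u(y)|\leq C|x-y|\,G(x)+\int_{|z-y|<|x-y|}\frac{\rho(z)}{|z-y|}\,dz .
\end{equation}
The first term contributes at most
\[
C\int G\min(\lambda,\rho^H*\chi_\eps)\leq C\|G\|_{L^{15/7}}\lambda^{7/15}\|\rho^H\|_{L^1}^{8/15},
\]
which is small for large $H$, uniformly in $\eps$.

Let $B_j(x)=B(x,2^{j+1}\eps)$. If $\rho_\eps(x)\leq\lambda$, then $\int_{B_j(x)}\rho\leq C\lambda\eps^32^{4j}$, because $\rho\geq0$. We decompose dyadically in $|x-y|$, and use the Hardy-Littlewood-Sobolev inequality and interpolation. At such a point $x$, the second term of \eqref{asym} contributes at most
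\[
C\sum_{j\geq0}\eps^{-4}2^{-5j}\|\rho\|_{L^{6/5}(B_j(x))}^2
\leq C\sum_{j\geq0}\eps^{-4}2^{-5j}(\lambda\eps^32^{4j})^{1/3}\|\rho\|_{L^{5/4}(B_j(x))}^{5/3}.
\]
The integral in $x$ of the right hand side is at most
\[
C\lambda^{1/3}\|\rho\|_{L^{5/4}}^{5/4}\sum_{j\geq0}2^{-2j/3}\sup_x\|\rho\|_{L^{5/4}(B_j(x))}^{5/12},
\]
which tends to $0$ with $\eps$. This proves the equation for $\beta(\rho)$. Its flux is integrable, so $\int\beta(\rho(t))=\int\beta(\rho_0)$.
\end{proof}

\subsection{Existence and uniqueness}
Existence follows from Lemma \ref{compact} with $q=5/4$, applied to the regular solutions with data $\min(\rho_0,n)$.

For uniqueness we follow \cite{MS}. By Lemma \ref{renorm}, any solution in the class of (i) is bounded in $L^1\cap L^{3,\infty}$, so that $\int_{B(x,R)}\rho(t)\leq C\min(R^2,1)$. Hence $u$ is bounded. Using the first bound of \eqref{Kbounds} on $B(x,2|x-y|)$ and the last one outside, we get
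\begin{equation}\label{LL}
\int|K(x-z)-K(y-z)|\,\rho(t,z)\,dz\leq C\omega(|x-y|),\qquad\omega(d)=d\log(e+1/d).
\end{equation}
So $u$ is log-Lipschitz and has a measure-preserving flow. The bounded solutions $\beta(\rho)$ are transported by this flow \cite{DL}, and therefore so is $\rho$.

Given two such solutions $\rho_1,\rho_2$, with flows $X^1,X^2$, let $F(t)=\int|X^1_t-X^2_t|\rho_0$. Then
\[
F'\leq\int|u_1(X^1_t)-u_1(X^2_t)|\,\rho_0+\iint|K(z-X^1_t(y))-K(z-X^2_t(y))|\,\rho_2(t,z)\rho_0(y)\,dz\,dy .
\]
By \eqref{LL} and the concavity of $\omega$, this gives $F'\leq C\omega(F)$. Osgood's lemma yields $F=0$. \qed

\section{Proof of Proposition \ref{transfer}}\label{sec-transfer}

\subsection{Conventions and start of the induction}
We set
\[
w=S^3,\qquad M=\frac{N^2}w=Nc_*,\qquad c_\flat=\frac{c_*}{S^2},\qquad\Gamma=10sN .
\]
In this section $C$ depends only on $q$, and not on $s$, $A$ or $n$. We write $\alpha\lesssim\beta$ for $\alpha\leq Cs^C\beta$; for instance $\log N\lesssim1$. The integer $s$ is taken large depending on $q$. Then powers of $s$ are negligible against positive powers of $S$, and powers of $S$ against positive powers of $N$.

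We construct the transfers by induction on $n$, and check (e) at the very end. For $n=0$, we let $a+g$ evolve for a short time $\tau>0$ and jump to $(a+h)^\tau$. Here $\psi=0$, and (c) holds because $\supp(g+h)^\tau$ has diameter at most $2sNc$.

Assume that transfers of depth $n$ exist, and consider data for a transfer of depth $n+1$. We may assume $m>0$ and, decreasing $r$, that $m=2Ur$. Replacing $\rho$ by $r^2U^{-1}\rho(rt/U,rx)$, we reduce to
\[
U=r=1,\qquad m=2,\qquad c\geq S^3N .
\]
We stop the whole construction as soon as $\cI((a+g+h)^t)\geq N^{-2}$, which is the second case of (d). Every estimate below, up to a given time, only uses what has happened before that time. We may thus argue as if
\begin{equation}\label{ambient}
\cI((a+g+h)^t)\leq N^{-2}
\end{equation}
held throughout. A density $f$ introduced at a later time is transported from that time on, and is still denoted by $f^t$.

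\subsection{Batches of transfers}

\begin{lem}\label{batch}
Let $S\leq\nu\leq N$ and $d\nu^5\geq S^3N$. Let $\tilde a,g_k,h_k\in\cE$, for $1\leq k\leq L$, satisfy
\[
\int g_k=\int h_k,\qquad\supp g_k\subset Q(y_k,10d),\qquad\supp h_k\subset Q(y_k-\Gamma de_3,10d).
\]
Put $\tilde g=\sum g_k$, $\tilde h=\sum h_k$, $\tilde m=\int\tilde g$, and assume $LS^3\leq\tilde m\nu^3$. If $\rho(t_0)=\tilde a+\tilde g$, the solution can be continued by at most $C\tilde m\nu^3$ transfers of depth $n$, until either $\rho(t)=(\tilde a+\tilde h)^t$ or one of the inequalities
\begin{equation}\label{running}
\cI((\tilde a+\tilde g+\tilde h)^t)<\nu^{2+\delta}N^{-2},\qquad\sup_x|X_t(x)-X_{t_0}(x)|_N<d/S
\end{equation}
fails. During this \emph{batch}, $\rho=\tilde a^t+\tilde\phi+\tilde\psi$ with $0\leq\tilde\phi\leq(\tilde g+\tilde h)^t$ and $\tilde\psi\geq0$, and:
\begin{itemize}
\item the duration is $\lesssim\tilde m\nu^{1-\delta}Nd$, and the jumps add up to at most $2^{1-n}\Gamma d\tilde m$;
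\item the drift of $\tilde\psi$ is at most $C\tilde mc_*\nu^{-2-\delta/2}(d/N)^\kappa$;
\item $\|\tilde\psi\|_{L^q}\leq A/2$, and $\tilde\psi$ is supported within distance $C\Gamma d$ of the points $y_k$.
\end{itemize}
\end{lem}

\begin{proof}
Cut $g_k$ and $h_k$ into at most $CS^3$ pieces, each supported in a cylinder of radius $5d/S$ centred in the original one. Matching the masses in order, we obtain at most $CS^3$ pairs of fractions of these pieces, the two members of a pair having the same mass. Subdivide the pairs so that each has mass at most $2\nu^{-3}$. There are now at most $CLS^3+\tilde m\nu^3\leq C\tilde m\nu^3$ pairs in all.

We treat the pairs one after the other, in their current transported position, by transfers of depth $n$ with parameters
\[
c'=10d,\qquad U'=\nu^{2+\delta},\qquad r'=\nu^{-5-\delta}.
\]
All the remaining density plays the role of $a$. Note that $\Gamma d=sNc'$. As long as \eqref{running} holds, the pieces stay in cylinders of radius $c'/S$ with the same centres, and the transfers are complete. The estimates follow by summation, since $(5+\delta)\kappa\leq\delta/2$ and $U'(r')^\theta=\nu^{-\delta\theta}\leq1/2$ by \eqref{exponents}.
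\end{proof}

\subsection{Strings and moves}
Let $D=N(\cos\vartheta,0,\sin\vartheta)$, where $|\vartheta|\leq\pi/4$ will be chosen in Section \ref{assembly}. The objects below come in two copies, indexed by $\iota\in\{0,1\}$ and separated by $D$.

A \emph{path} is a sequence $y=(y_1,\dots,y_M)$ with $|y_{i+1}-y_i+e_3|\leq2/N$. It satisfies $|y_i-y_j|_N\leq2|i-j|/N$. For $d\geq w$, a \emph{$(y,d)$-string} is a sum of $2M$ nonnegative \emph{packets}, indexed by $(i,\iota)$, each of mass $1/M$, bounded by $1/(M|Q(0,d)|)$ and supported in $Q(y_i+\iota D,2d)$. We speak of \emph{loose} packets and strings if $2d$ is replaced by $3d$. The \emph{exact} packet is the uniform density of mass $1/M$ on $Q(y_i+\iota D,d)$.

The potential $|\cdot|^{-1}*k$ of a loose packet $k$ at a point $x$ is $\lesssim M^{-1}(Nd+|(x-y_i-\iota D)_3|)^{-1}$. Summing over the packets, a loose string $\Sigma$ satisfies
\begin{equation}\label{Istring}
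\cI(\Sigma)\lesssim\frac1{M+Nd}.
\end{equation}
Its mass per unit height is at most $C/M$. So if $x$ is at horizontal distance at least $w$ from $\supp\Sigma$, then
\begin{equation}\label{Lipstring}
\int\frac{\Sigma(z)}{|x-z|^2}\,dz\leq\frac CM\int_\R\frac{dl}{w^2+l^2}\leq\frac C{N^2}.
\end{equation}

\begin{lem}\label{move}
Let $d\geq w$ be a power of $2$ and $d',d''\in\{d,2d\}$. Let $y,y'$ be paths with $|y'_i-y_i+\Gamma de_3|_N\leq2d$ for all $i$. Set
\[
\nu=S\quad\text{if }d\geq N,\qquad\nu=\max(S^2,c_*/d)\quad\text{if }d<N .
\]
If $\rho-a^t$ is a $(y,d')$-string at some time, one batch turns it into a $(y',d'')$-string. This \emph{move of size $d$} lasts $\lesssim\nu^{1-\delta}Nd$ and displaces no trajectory by more than $d/S$ for $|\cdot|_N$. The drift of $\psi$ during the move is
\begin{equation}\label{movedrift}
\lesssim S^2+c_*S^{-2}(d/N)^\kappa .
\end{equation}
If $d\geq N$, the first string may be replaced by $g^t$, provided it is supported in $Q(y_1,5d)$, or the second one by $h^t$, provided it is supported in $Q(y'_1,5d)$, at the start of the move.
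\end{lem}

In these two variants we take $\phi=\min(\tilde\phi,g^t)$ and $\phi=\min(\tilde\phi,h^t)$ respectively. At all other stages of the construction $\phi=0$. In every case $\psi=\rho-a^t-\phi$.

\begin{proof}
Let $\tilde g$ be the given string and $\tilde h$ the exact $(y',d'')$-string, so that $\tilde m=2$. In each copy, gather the packets in groups of at most $Nd$ consecutive indices. This gives $L=2\lceil c_*/d\rceil$ pairs with supports as in Lemma \ref{batch}. In the two variants we take $L=1$. The conditions $LS^3\leq2\nu^3$ and $d\nu^5\geq S^3N$ are clear if $d\geq N$. Otherwise they follow from $\nu\geq S^2$ and $\nu d\geq c_*$.

It remains to see that \eqref{running} cannot fail. Up to the first failure, the transported strings are loose. By \eqref{ambient} and \eqref{Istring}, the potential in \eqref{running} is $\lesssim N^{-2}$ if $d\geq N$, and $\lesssim S^3N^{-2}$ if $d<N$. In both cases it is less than $\nu^2N^{-2}$.

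We turn to the displacement, noting that $\nu\leq c_*/w$. The contribution of $a^t+\phi$ is $\lesssim\nu d/N\leq d/w$. That of the strings is $\lesssim\min(\nu,\nu d/c_*)\leq\min(S^2,d/w)$. That of $\tilde\psi$ is at most $Cc_*\nu^{-2}(d/N)^\kappa\leq Cd/S^2$. The total is $\lesssim d/S^2$, hence less than $d/S$. The last two contributions also give \eqref{movedrift}.
\end{proof}

\subsection{The flight of a pair of droplets}
We now let two droplets absorb a string while they fall, and then deposit another one. Set $\mu_i=\min(i,2M-i)/M$ for $1\leq i\leq2M$. Starting from $R_1=1$ and $z_1=0$, define for $1\leq i<2M$
\[
\eta_i=\frac{S^{1/2}}{N^2\mu_i},\qquad
R_{i+1}=\begin{cases}R_i+\eta_i&\text{if }i<M,\\R_i-\eta_i&\text{if }i\geq M,\end{cases}
\qquad\tau_i=\frac{5\pi R_i}{\mu_i},\qquad z_{i+1}=z_i-e_3+5\pi R_iK(D).
\]
Since $\sum_{i<2M}1/\mu_i\leq Cs^2M$, we have
\begin{equation}\label{sums}
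|R_i-1|\leq\sum_j\eta_j\lesssim S^{-5/2},\qquad\sum_j\tau_j\leq Cs^2M .
\end{equation}
Thus $z^-=(z_i)_{i\leq M}$ and $z^+=(z_{M+i})_{i\leq M}$ are paths, contained in the plane $\{x_2=0\}$.

Let $H_i=\mu_i/|B(0,R_i)|$. From $i$ to $i+1$ the relative change of the mass is $1/(M\mu_i)=S^{5/2}\eta_i$, which dominates that of the volume. So $H_i$ increases up to $i=M$ and then decreases, and $|H_{i+1}-H_i|\leq C/M$.

\begin{lem}\label{flight}
Let $\xi\in\R^3$. If $\rho-a^t$ is a $(\xi+z^-+\Gamma we_3,w)$-string at some time, it can be turned into a $(\xi+z^+-\Gamma we_3,w)$-string in a time at most $Cs^2M$. This \emph{flight} consists of regular evolutions and of $2M$ batches with $d=w$, $\nu=N$, $\tilde m=2/M$. Apart from the terms $\tilde\psi$ of these batches, $\rho-a^t$ is bounded by $C$.

Between any two times of the flight, each trajectory moves by at most $Cc_*$ for $|\cdot|_N$, and its second coordinate by at most $Cw$. If $|x_2-\xi_2|\geq7w$ at the start, it moves by a Euclidean distance $\lesssim1$.
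\end{lem}

\begin{proof}
By translation we assume $\xi=5we_2$. Loose packets of the two strings then lie in $\{x_2\geq2w\}$.

\smallskip\noindent\emph{Step 1: the construction.}
The flight has $2M$ stages. Stage $i<2M$ starts at a time $t_i$ and lasts $\tau_i$; it is a batch followed by a regular evolution. Stage $2M$ is a batch only.

Let $\Sigma(t)$ be the sum of the packets which are present at time $t$ and are not involved in a running batch, and let $v=K*\Sigma$. The droplets have centres $\zeta_\iota(t)$, defined by $\zeta_\iota(t_1)=\iota D$ and
\[
\dot\zeta_\iota=-\frac{e_3}{\tau_i}+\mu_iK(D)+v(t,\zeta_\iota)\qquad\text{during stage }i<2M .
\]
At time $t_i$ the density will be $a^t+f_0+f_1$ plus packets. Here $f_\iota=0$ if $i=1$, and for $i\geq2$
\begin{equation}\label{sandwich}
f_\iota=H_{i-1}\mathbf 1_{F_\iota},\qquad B(\zeta_\iota(t_i),R_{i-1}-\eta_{i-1})\subset F_\iota\subset B(\zeta_\iota(t_i),R_{i-1}+\eta_{i-1}),\qquad\int f_\iota=\mu_{i-1}.
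\end{equation}
Let $b_\iota=H_i\mathbf 1_{B(\zeta_\iota(t_i),R_i)}$. Then $b_\iota\geq f_\iota$ if $i\leq M$, and $b_\iota\leq f_\iota$ if $i>M$. In both cases $|b_\iota-f_\iota|$ has mass $1/M$. It is bounded by $C/M$ outside a spherical shell of width $2\eta_{i-1}$, and by $C\mu_{i-1}$ in that shell. Hence
\begin{equation}\label{Icorr}
\cI(b_\iota-f_\iota)\leq\frac CM+\frac{CS^{1/2}}{N^2}\leq\frac CM .
\end{equation}

We apply Lemma \ref{batch} with $d=w$, $\nu=N$, $L=2$ and $\tilde m=2/M$, as follows.
\begin{itemize}
\item If $i\leq M$, then $g_\iota$ is the packet $(i,\iota)$ of the first string, and $h_\iota=b_\iota-f_\iota$.
\item If $i>M$, then $g_\iota=f_\iota-b_\iota$, and $h_\iota$ is the exact packet $(i-M,\iota)$ of the second string.
\end{itemize}
During the stage,
\begin{equation}\label{decomp}
\rho=a^t+\Sigma+b_0^t+b_1^t+E+\tilde\psi,
\end{equation}
where $|E|\leq(\tilde g+\tilde h)^t$ during the batch, and $E=\tilde\psi=0$ after it. The functions $b_\iota^t$ at the end of the stage are the next $f_\iota$. As $H_{2M}=0$, nothing is left of the droplets after the last stage.

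For $i<2M$, let $\bar b_\iota(t)=H_i\mathbf 1_{B(\zeta_\iota(t),R_i)}$, and let $Y^\iota_t$ be the flow, starting at time $t_i$, of
\[
\bar u_\iota(t,x)=(K*\bar b_\iota(t))(x)+\mu_iK(D)+v(t,\zeta_\iota(t)).
\]
By \eqref{HR}, this flow transports $b_\iota$ to $\bar b_\iota(t)$. The field $\bar u_\iota$ is $C\mu_i$-Lipschitz and $\mu_i\tau_i\leq C$, so $Y^\iota_t$ and its inverse are $C$-Lipschitz. Put
\[
\Delta(t)=\max_\iota\ \sup_{|x-\zeta_\iota(t_i)|\leq2}|X_t\circ X_{t_i}^{-1}(x)-Y^\iota_t(x)| .
\]
We argue by continuity in time. We assume that so far $\Delta\leq\eta_i$ in each stage $i$, and that all the packets, including those being created or removed, have remained loose. We shall improve both bounds.

\smallskip\noindent\emph{Step 2: the batches.}
By \eqref{Istring} and \eqref{sums}, $\int\|v\|_{L^\infty}dt\lesssim1$. Therefore, during stage $i$,
\begin{equation}\label{centres}
|\zeta_\iota(t)-z_i-\iota D|\lesssim1 .
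\end{equation}
So the support conditions of Lemma \ref{batch} hold. The batch lasts $\lesssim w^2N^{-\delta}$, which is less than $1\leq\tau_i$. The drift of $\tilde\psi$, measured in the Euclidean norm, is at most
\[
CN\cdot M^{-1}c_*N^{-2-\delta/2}\leq N^{-2}.
\]
The packets and droplets have bounded total mass and density, so the potential in \eqref{running} is at most $C<N^\delta$. The displacement during the batch is then at most $1<w/S$. Hence \eqref{running} does not fail.

\smallskip\noindent\emph{Step 3: the shape of the droplets.}
The trajectories which enter the definition of $\Delta$ stay within distance $C$ of $\zeta_\iota$. Along them we compare $K*\rho$ with $\bar u_\iota$, using \eqref{decomp}.
\begin{itemize}
\item By \eqref{ambient}, $|K*a^t|\leq N^{-2}$. By \eqref{Lipstring}, $|v-v(t,\zeta_\iota)|\leq CN^{-2}$.
\item By \eqref{stab}, $|K*(b_\iota^t-\bar b_\iota)|\leq C\mu_i\Delta$.
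\item By \eqref{centres} and the evenness of $K$, $|K*b^t_{1-\iota}-\mu_iK(D)|\lesssim N^{-2}$.
\item By \eqref{Istring}, \eqref{Icorr}, the bi-Lipschitz bound on $Y^\iota_t$ and \eqref{stab}, $\|K*E\|_{L^\infty}\leq Cs^C/M+C\mu_i\Delta$. The integral of $Cs^C/M$ over the batch is $\lesssim w^3N^{-2-\delta}$, hence at most $N^{-2}$.
\item The time integral of $K*\tilde\psi$ is at most $N^{-2}$ by Step 2.
\end{itemize}
It follows that
\[
\Delta(t)\leq C\mu_i\int_{t_i}^t\Delta+Cs^CN^{-2}\tau_i .
\]
Gronwall's lemma gives $\Delta\lesssim1/(N^2\mu_i)$, so $\Delta\leq\eta_i/2$.

At the end of the stage, $b_\iota^t$ is thus the image of $\bar b_\iota(t)$ by a homeomorphism which moves the points of the closed ball by less than $\eta_i$. The image of this ball lies in the concentric ball of radius $R_i+\eta_i$. It contains the one of radius $R_i-\eta_i$, since the latter is connected, contains the image of the centre, and misses the image of the sphere. This is \eqref{sandwich} for $i+1$.

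\smallskip\noindent\emph{Step 4: the other trajectories.}
By the bounds above and \eqref{sums}, the terms of \eqref{decomp} other than $b_0^t+b_1^t$ have Euclidean drift $\lesssim1$ over the whole flight.

Let $i(t)$ be the current stage. Say that a trajectory $\gamma$ is \emph{far} at time $t$ if $|\gamma(t)-z_{i(t)}-\iota D|\geq w$ for both $\iota$. We claim that $\gamma$ moves by $\lesssim1$ on any time interval on which it is far.

Indeed, let $l_\iota(t)=(\gamma(t)-z_{i(t)}-\iota D)_3$. On such an interval,
\[
|(K*b_\iota^t)(\gamma(t))|\leq\frac{C\mu_{i(t)}}{w+|l_\iota(t)|}.
\]
So the droplets move $\gamma$ by at most $C/w$ per stage, while $z_i$ descends by almost $1$. Consequently $l_\iota(t')-l_\iota(t)\geq\frac12(i(t')-i(t))-w$ for $t<t'$, and $l_\iota$ visits any interval of length $w$ during at most $Cw$ stages. The total contribution of the droplets is then at most $C\log M$, which proves the claim.

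A trajectory with $|x_2|\geq2w$ at some time therefore stays far afterwards, and moves by $\lesssim1$. This applies to the packets. Hence they remain loose with room to spare, and those of the second string stay in the cylinders of radius $2w$. The continuity argument is closed.

Finally consider any trajectory on any time interval. It cannot come within distance $w$ of both $z_{i(t)}$ and $z_{i(t')}+D$. Otherwise its first coordinate would change by $N/2$ on an interval where it is far, because $D_1\geq N/\sqrt2$ and $|z_i|_N\leq4c_*$. Apply the claim before the first and after the last time at which it is not far. We find that its displacement is $z_j-z_i+O(w)$ for some $i,j$. This gives the stated bounds.
\end{proof}

\subsection{Construction of the transfer}\label{assembly}
Let $c_0$ be the power of $2$ with $c/S\leq c_0<2c/S$; note that $c_0\geq S^2N$. Set
\[
Z=x_1-x_0+4\Gamma c_0e_3,\qquad\Pi=M(-e_3+5\pi K(D))-3\Gamma c_\flat e_3 .
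\]
After a rotation about the vertical axis, $Z_2=0$. As $s\to\infty$,
\[
|Z_1|\leq3c,\qquad Z_3=-(1+o(1))sNc,\qquad\Pi_1=-\frac{5M}{16N}\sin2\vartheta,\qquad\Pi_3=-(1+o(1))M .
\]
By the intermediate value theorem we can choose $\vartheta$ so that $\Pi$ is parallel to $Z$. Let $J=\lfloor|Z|/|\Pi|\rfloor$, so that $1\leq J\leq2sc/c_*$. For $0\leq j<J$ define
\[
\xi_j=x_0-2\Gamma c_0e_3+j\Pi+\frac{j\bmod s}{s}\,c_\flat e_2,\qquad y^j=\xi_j+z^-,\qquad\bar y^j=\xi_j+z^+ .
\]
The shifts along $e_2$ will prevent a trajectory from being carried along by many flights in a row.

We use three kinds of moves, described by the strings which they exchange:
\[
\begin{array}{lrcl}
\text{contraction:}&(y^j+2\Gamma de_3,2d)&\longrightarrow&(y^j+\Gamma de_3,d),\\[2pt]
\text{expansion:}&(\bar y^j-\Gamma de_3,d)&\longrightarrow&(\bar y^j-2\Gamma de_3,2d),\\[2pt]
\text{switch:}&(\bar y^j-\Gamma c_\flat e_3,c_\flat)&\longrightarrow&(y^{j+1}+\Gamma c_\flat e_3,c_\flat).
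\end{array}
\]
The first two are moves of size $d$. The switch is a move of size $c_\flat$, because \eqref{sums} gives
\[
|z_{M+i}-z_i-M(-e_3+5\pi K(D))|\lesssim c_*S^{-5/2},
\]
and hence $|y^{j+1}_i-\bar y^j_i+3\Gamma c_\flat e_3|_N\leq2c_\flat$.

The transfer of depth $n+1$ is the following sequence.
\begin{itemize}
\item \emph{Initial phase.} A move of size $c_0$ turns $g$ into a $(y^0+\Gamma c_0e_3,c_0)$-string. This is the first variant of Lemma \ref{move}, with $y_1=x_0$. We then contract down to the size $c_\flat$.
\item \emph{Cycles $j=0,\dots,J-1$.} We contract from $c_\flat$ down to $w$, perform the flight with $\xi=\xi_j$, and expand back to $c_\flat$. If $j<J-1$ we then switch.
\item \emph{Final phase.} We expand from $c_\flat$ up to $c_0$. A last move of size $c_0$ turns the resulting $(\bar y^{J-1}-\Gamma c_0e_3,c_0)$-string into $h^t$.
\end{itemize}
For the last move we take $y'=\bar y^{J-1}-2\Gamma c_0e_3$, so that $|y'_1-x_1|_N\leq Cc_*$. We need $\supp h^t\subset Q(x_1,2c_0)$ when it starts. This follows from the bounds on the duration and the drift proved below, applied to the part of the construction which precedes this move. Indeed, with \eqref{ambient}, they show that no trajectory has moved by more than $s^4c/N+c_*c/N\leq c/S$ for $|\cdot|_N$. Thus (d) holds.

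\subsection{The estimates}

\emph{Duration.} The flights take a time at most $CJs^2M\leq Cs^3Nc$. In each cycle there are at most $Cs^2$ moves. They have $\nu\geq S^2$ and $\nu d=c_*$, so each lasts $\lesssim S^{-2\delta}M$. Over all cycles this gives $\lesssim S^{-2\delta}Nc$. In the initial and final phases, the moves with $d<N$ take a total time $\lesssim S^2N^2\leq Nc/S$, and the others $\lesssim S^{1-\delta}Nc_0\leq2S^{-\delta}Nc$. Since $\delta>0$, the sum is at most $s^4Nc$.

\smallskip\noindent\emph{Proof of (a).} The mass of $\psi$ is at most $2$, by conservation of mass. Apart from the term $\tilde\psi$ of the running batch, $\psi$ is bounded by $C$. So $\|\psi\|_{L^q}\leq C+A/2\leq A$ if $A$ is large enough. Moreover $\psi$ is supported within distance $C\Gamma c_0\leq CsNc/S$ of the segment $[x_0,x_1]$, hence in $B(x_0,2sNc)$.

\smallskip\noindent\emph{Proof of (b).} By \eqref{movedrift}, summed over dyadic sizes, the drift during the initial and final phases is
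\begin{equation}\label{drift1}
\lesssim S^2\log c+c_*S^{-2}(c/N)^\kappa .
\end{equation}

Now fix a trajectory $\gamma$, and let block $k$ consist of the cycles with $ks\leq j<(k+1)s$. During a block, the moves displace $\gamma$ by $\lesssim c_\flat/S$ for $|\cdot|_N$, and the flights change $\gamma_2$ by at most $Csw$. Both quantities are much smaller than $c_\flat/s$, the gap between the second coordinates of the points $\xi_j$ of the block. So at most one flight of the block starts with $|\gamma_2-(\xi_j)_2|<7w$. By Lemma \ref{flight}, $\gamma$ moves by at most $Cc_*$ for $|\cdot|_N$ between any two times of the block. The contribution of $a^t$ is at most $1$, so that of $\psi$ is at most $Cc_*$.

In particular $\gamma_3$ changes by at most $CM$ in a block, whereas $\xi_{ks}$ descends by at least $sM/2$ from one block to the next. Let $l_k=(\gamma-\xi_{ks})_3$ at the start of block $k$. Then $l_{k+1}-l_k\geq sM/4$. Block $k$ lasts $\lesssim M$, and meanwhile $\psi$ is supported within distance $CsM$ of $\xi_{ks}$. So for all but at most $C$ values of $k$, $\gamma$ stays at distance at least $|l_k|/2\geq sM$ from $\supp\psi$, and the contribution of $\psi$ is $\lesssim M/|l_k|$. The drift during all the cycles is therefore at most
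\begin{equation}\label{drift2}
Cc_*+Cs^C\log c .
\end{equation}
Since $(c/N)^\kappa\geq S^{3\kappa}$ and $\log c\lesssim(c/N)^\kappa$, the sum of \eqref{drift1} and \eqref{drift2} is at most $c_*(c/N)^\kappa$.

\smallskip\noindent\emph{Proof of (c).} The sum of $d\tilde m$ over all the batches is at most $Cc_0+CJ(c_\flat+w)\leq Cc/S$. By Lemma \ref{batch},
\[
\cJ(\rho)\leq2^{1-n}\Gamma\,\frac{Cc}S\leq2^{-n}sNcm .
\]
All the conditions imposed on $s$ and $A$ are independent of $n$ and of the data. This completes the induction for (a)--(d).

\smallskip\noindent\emph{Proof of (e).} We return to the original units. A transfer of positive depth consists of regular evolutions and of transfers of the previous depth. Their number is bounded in terms of $cU/m$. These smaller transfers have masses at most $m/2$, and parameters $c'\leq c$ and $U'\leq N^3U$. We decompose in this way, repeatedly, all the transfers of mass larger than $\eps$. This stops after at most $\lceil\log_2(m/\eps)\rceil\leq n$ generations, and produces a bounded number of intervals. Regular evolutions, and transfers of mass at most $\eps$, are $\eps$-Lagrangian. The proof of Proposition \ref{transfer} is complete. \qed

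\section{Proof of Theorem \ref{thm1}(ii)}\label{sec-nonuniq}

Let $\rho_0\in L^1\cap L^p$ with $p>3/2$, and fix $q\in(6/5,5/4)$. It is enough to find infinitely many solutions which are bounded in $L^q$ and continuous in $L^1$.

Choose $x_0$ such that $g=\min(\rho_0,1)\mathbf 1_{Q(x_0,1/S)}$ has mass $m>0$. Set
\[
c=1,\qquad x_1=x_0-sNe_3,\qquad h=g(\cdot+sNe_3),\qquad a_n=\min(\rho_0,n)-g .
\]
By \eqref{Ibound} there is $V$ such that $\cI((a_n+g+h)^t)\leq V$ for all $n\geq1$ and any measure-preserving flow. Take $U>N^2V$ so large that $r=m/(2U)$ satisfies $S^3Nr\leq1$.

Proposition \ref{transfer} provides a transfer $\rho_n$ of depth $n$ with $a=a_n$. It is complete, and ends by the time $T_U=s^4N/U$. We continue it by the regular solution. By (a), $\rho_n$ is bounded in $L^\infty(0,\infty;L^1\cap L^q)$ uniformly in $n$. By (c), (e) and Lemma \ref{compact}, a subsequence converges to a weak solution $\rho^U$ with datum $\rho_0$, which is bounded in $L^q$ and continuous in $L^1$.

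We have $\rho_n(T_U)=(a_n+h)^{T_U}$. By (b), the flow has moved no point by more than $VT_U+2N\sigma$ at that time. This bound does not depend on $n$ and tends to $0$ as $U\to\infty$. Consequently
\[
T_U\to0\qquad\text{and}\qquad\rho^U(T_U)\to\rho_0-g+h\neq\rho_0\quad\text{in distributions, as }U\to\infty .
\]
Each $\rho^U$ is continuous at $t=0$, so the family $(\rho^U)$ contains infinitely many different solutions. \qed

\smallskip
Note that if $\rho_0$ is bounded, then $\rho^U$ is bounded on $[T_U,\infty)\times\R^3$.

\section{Proof of Theorem \ref{thm2}}\label{sec-measure}

As before we fix $q\in(6/5,5/4)$, and continuity in $L^1$ is enough. Let $m_0$ be the mass of $\rho_0$. We merge dyadic clouds one at a time, from the small scales to the unit scale.

\subsection{Merging the clouds}
For a half-open dyadic cube $E$ with side $\ell(E)\leq1$ and centre $x_E$, put
\[
\hat x_E=x_E-\Lambda\ell(E)e_3,\qquad\Lambda=2sNS .
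\]
List the dyadic cubes of side at most $1/2$ as $E_1,E_2,\dots$, each one coming after its parent unless this parent is a unit cube. Let $\mathcal F_k$ consist of the unit cubes and of $E_1,\dots,E_k$. Let $\ell_k$ be the smallest side in $\mathcal F_k$, and $E^k(x)$ the smallest cube of $\mathcal F_k$ containing $x$. Set $m_k(E)=\rho_0(\{x:E^k(x)=E\})$.

A \emph{state of level $k$} is a sum $f=\sum_{E\in\mathcal F_k}f_E$ with
\[
0\leq f_E\leq\frac{m_k(E)}{\ell(E)^3},\qquad\int f_E=m_k(E),\qquad\supp f_E\subset\bar B\big(\hat x_E,(1+2^{-k})\ell(E)\big).
\]
Such states exist. They are bounded by $m_0\ell_k^{-3}$ and satisfy
\begin{equation}\label{close}
\|f-\rho_0\|_*\leq(\Lambda+3)\int\ell(E^k(x))\,d\rho_0(x).
\end{equation}
The right hand side is at most $(\Lambda+3)m_0$, and tends to $0$ as $k\to\infty$ by dominated convergence.

Let $f$ be a state of level $k\geq1$, and let $E'$ be the parent of $E_k$. We apply Proposition \ref{transfer} with $g=f_{E_k}$, $a=f-g$, with $h$ the uniform density of mass $\rho_0(E_k)$ on $B(\hat x_{E'},\ell(E'))$, and with
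\[
x_0=\hat x_{E_k},\qquad x_1=\hat x_{E'},\qquad c=2S\ell(E_k),\qquad U=U_k,\qquad r=m_0/U_k .
\]
By \eqref{Ibound}, $\cI((a+g+h)^t)\leq V_k$ for some $V_k$ independent of $f$. Put $T_k=s^4Nc/U_k$, and fix $U_k$ so large that
\[
c\geq S^3Nr,\qquad U_k>N^2V_k,\qquad T_k\leq2^{-k-1}T,\qquad V_kT_k+2N\sigma\leq2^{-k}\ell_k .
\]
The transfer is complete, and we prolong it by the regular solution up to the time $T_k$. No trajectory has then moved by more than $2^{-k}\ell_k$, so we have reached a state of level $k-1$. Meanwhile the $L^q$ norm is bounded independently of $f$ and of the depth.

\subsection{Passage to the limit}
Let $t_k=\sum_{j>k}T_j$, so that $t_k$ decreases to $0$ and $t_0\leq T/2$. Define $\rho_n$ on $[t_n,\infty)$ as follows. Start from a state of level $n$. Pass from level $k$ to level $k-1$ during $[t_k,t_{k-1}]$, for $k=n,\dots,1$, and follow the regular solution after $t_0$. The depths are taken at least $n$, and large enough that $\cJ(\rho_n)\leq1/n$.

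By Lemma \ref{compact} and a diagonal argument, a subsequence converges to a function
\[
\rho\in C((0,\infty);L^1)\cap L^\infty_{\loc}((0,\infty);L^q),
\]
which is a weak solution on each $[t_k,\infty)$ and is bounded by $m_0$ for $t\geq t_0$. The bound \eqref{close} implies tightness, so it passes to the limit and holds for $f=\rho(t_k)$. In particular $\rho(t_k)\to\rho_0$.

It remains to bound the flux near $t=0$. By \eqref{Kbounds} we have $|u|\leq-2u_3$. Testing the equation on $[t_k,t_0]$ with smooth bounded $1$-Lipschitz approximations of $x_3$, we obtain
\[
\int_{t_k}^{t_0}\!\!\int\rho|u|\leq-2\int_{t_k}^{t_0}\!\!\int\rho u_3\leq2\|\rho(t_0)-\rho(t_k)\|_*\leq4(\Lambda+3)m_0 .
\]
So $\rho u$ is integrable up to $t=0$. Letting $k\to\infty$ in the weak formulation on $[t_k,\infty)$ shows that $\rho$ is a weak solution with datum $\rho_0$.

Finally, $\rho(t_0)$ is bounded and nonzero. Section \ref{sec-nonuniq}, with $T_U\leq T/2$, gives infinitely many ways to continue $\rho$ after $t_0$, all bounded for $t\geq T$. This proves Theorem \ref{thm2}. \qed

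\end{document}
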